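\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}

\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{Learning Latent Markov Decision Processes with Few Contexts in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reinforcement learning when each episode is generated by one of $M$ unknown Markov decision processes and the agent is never told which one. For fixed $M$, polynomially many episodes are known to suffice, but the existence of a polynomial-time algorithm has been open even for $M=2$. We give such an algorithm for every fixed $M$, with no separation, reachability, or rank condition. With horizon $H$, $S$ states, $A$ actions, and $R$ reward values, it finds an $\ve$-optimal history-dependent policy in time $(HSARM/\ve)^{O(M)}$ from $(HSARM\log(2/\ve))^{O(M)}\ve^{-2}$ episodes. The only optimization problems it solves are linear programs. A known sample lower bound shows that the exponent of the problem size cannot be $o(M)$. We show that, under the randomized exponential time hypothesis, neither can the exponent of $1/\ve$ in the running time.
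\end{abstract}

\section{Introduction}

Many sequential decisions concern a subject whose type is hidden and stays fixed during the interaction. The subject may be a patient whose disease follows one of several models \citep{steimle21}, a visitor to a web site \citep{hallak15}, or an unlabeled task \citep{brunskill13}. A good policy has to gather evidence about the type and act on it within a single episode.

The standard model for these problems is the latent Markov decision process (LMDP). In each episode, nature draws a context $m\in\{1,\ldots,M\}$ with probability $w_m$ and does not disclose it. Under a policy $\pi$, the states $s_t$, actions $a_t$, and rewards $r_t$ have joint probability
\begin{equation}\label{model}
\sum_{m=1}^M w_m\,\nu_m(s_1)\prod_{t=1}^H \pi(a_t|s_1,a_1,r_1,\ldots,s_t)\,P_{m,t}(r_t,s_{t+1}|s_t,a_t),
\end{equation}
where the weights $w_m$, the initial distributions $\nu_m$, and the kernels $P_{m,t}$ are unknown. The value of $\pi$ is the expectation of $r_1+\cdots+r_H$. A policy is $\ve$-optimal if no history-dependent policy exceeds its value by more than $\ve$.

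Several papers study planning when the parameters are known. Exact planning is PSPACE-hard if $M$ is part of the input \citep{steimle21}. For fixed $M$, discretizing the posterior gives an $\ve$-optimal policy in polynomial time \citep{pineau03,kwon21a}. Most results on learning restrict the model. \citet{brunskill13}, \citet{hallak15}, \citet{kwon21a}, and \citet{chen24} assume that the contexts are separated and that the horizon is long enough to tell them apart. \citet{golowich22} learn partially observable processes in quasi-polynomial time under an observability condition that excludes general LMDPs.

Much less is known without such conditions. \citet{kwon21a} show that the number of episodes must be exponential in $M$, so the natural goal is polynomial complexity for fixed $M$. \citet{kwon21b} reach this goal for two equally likely contexts that have the same transition probabilities and differ only in rewards. \citet{kwon23} extend the sample bound for this reward-mixing model to every $M$. Their method solves a system of polynomial moment inequalities, and they leave its computation as an open problem. For general LMDPs, \citet{kwon24} obtain a sample bound that is polynomial for fixed $M$. Their algorithm repeatedly searches a likelihood confidence set for two LMDPs that disagree under some policy. A direct implementation of this search takes time exponential in the number of states. Thus it has remained open whether (\ref{model}) can be learned in polynomial time, even for $M=2$.

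Two difficulties interact. The parameters of (\ref{model}) are not identified in general, so they cannot be estimated one at a time. Moreover, the correlations that reveal the context can be measured only after the agent has learned to reach the right states in the right context.

\begin{example}[Opposite contexts]\label{ex}
Take one state and two equally likely contexts. Rewards are $\pm1$, with mean $\mu_t(a)$ in the first context and $-\mu_t(a)$ in the second. Every fixed sequence of actions has value zero, and no single reward carries information about $\mu$. Yet an adaptive policy can have value of order $H$. To learn one, the agent must measure the correlation between rewards at two steps. In a general LMDP, each of the two steps may lie at the end of a long, unknown path that is open in some contexts and closed in others.
\end{example}

We show that every LMDP can be learned in time polynomial in the problem size and $1/\ve$, with degree $O(M)$ (Proposition \ref{main}). As far as we know, this is the first polynomial-time guarantee for unrestricted LMDPs with any $M\geq2$. It also answers the computational question for reward-mixing models. The number of episodes grows as $\ve^{-2}$ up to logarithms, and the degree of the running time is optimal up to a constant factor (Section \ref{sec:lower}).

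The algorithm never fits an LMDP. It keeps a short list of experiments for each segment of an episode, and enlarges the lists until they predict their own one-step extensions in all tests made of $O(M)$ segments. A prediction error can survive these tests by cancelling across contexts. The main step of the proof shows that this cannot happen $M+2$ times in succession: errors that pass the tests are nearly orthogonal in a space of dimension $M$, so their product is small in every context that matters.

The construction uses several known devices. \citet{kwon24} explore LMDPs by concatenating $O(M)$ policies and track coverage segment by segment. The sufficiency of low-order moments for mixtures goes back to work on product distributions \citep{feldman08,chenmoitra19}. Growing a table of tests until it is closed is the method of \citet{angluin87}. \citet{liu24} and \citet{golowich25} develop robust versions for low-rank sequence models with query access, and we follow the latter in computing bounded coefficients by linear programming and counting updates with a determinant. We also use the barycentric spanners of \citet{awerbuch08}, and we truncate the process at poorly covered states as in \citet{golowich22} and \citet{mhammedi23}.

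Section \ref{sec:main} states the main result, Section \ref{sec:alg} describes the algorithm, and Section \ref{sec:lower} gives the lower bounds. Section 5 contains closing remarks, and Section \ref{sec:proofs} the proofs. Products, absolute values, and inequalities of vectors in $\mathbb{R}^M$ are coordinatewise. We write $\one$ for the vector of ones, $U:=[-1,1]^M$, and $\av{y}:=\sum_m w_m y(m)$. Sums and multiples of sets are taken elementwise.

\section{Learning a Latent MDP with Few Contexts}\label{sec:main}

The learner interacts with (\ref{model}) through complete episodes, each with an independently drawn context. We impose only the following conditions.

\begin{assumption}\label{a1}
(a) There are $S$ states, $A$ actions, and $R$ possible rewards, which are rational numbers in $[-1,1]$. (b) There are at most $M$ contexts. (c) The learner knows $H$, $M$, and the three finite sets in (a).
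\end{assumption}

Assumption \ref{a1}(a) is the tabular setting of \citet{kwon24}, except that our kernels may also depend on time. Assumption \ref{a1}(b) allows weights that are zero or arbitrarily small, and contexts that agree on most of the state space. Nothing is assumed about which states can be reached.

Our main result follows. Running times omit a factor polynomial in the bit length of the input.

\begin{proposition}\label{main}
Suppose that Assumption \ref{a1} holds, and let $\ve,\delta\in(0,1/2]$ be rational. With probability at least $1-\delta$, the algorithm of Section \ref{sec:alg} returns an $\ve$-optimal policy, uses at most
\[
\big(HSARM\log(2/\ve)\big)^{O(M)}\,\ve^{-2}\log(2/\delta)
\]
episodes, and runs in time
\[
(HSARM/\ve)^{O(M)}\log^{O(1)}(2/\delta).
\]
The implied constants are absolute. The policy is an explicit deterministic finite-state controller.
\end{proposition}

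Two remarks describe the scope of this result.

\begin{remark}
Exploration does not use the objective. On the same event of probability $1-\delta$, and with no further episodes, the algorithm finds an $\ve$-optimal policy for every objective $\sum_t g_t(s_t,a_t,r_t,s_{t+1})$ with given rational $g_t$ in $[-1,1]$.
\end{remark}

\begin{remark}
The algorithm does not estimate $w_m$ or $P_{m,t}$. Its advantage over \citet{kwon24} is computational. We have not optimized the constants in the exponents and do not claim a smaller number of episodes.
\end{remark}

\section{The Algorithm}\label{sec:alg}

\subsection*{Binary form}

We first rewrite the LMDP as a graph with $N$ nodes in layers $0,\ldots,n$. The first and last layers consist of single nodes $o$ and $\dagger$. Let $\ell(u)$ be the layer of $u$, and write $u\prec v$ if $\ell(u)<\ell(v)$. Each $u\neq\dagger$ has two edges $e_0,e_1$, which lead to nodes $u_0,u_1$ of the next layer and carry known rewards $g_{u,0},g_{u,1}\in[-1,1]$. At a \emph{decision node}, the agent chooses the edge, and we set $p_{u,0}=p_{u,1}=\one$. At a \emph{chance node}, edge $e_i$ is traversed with unknown probability $p_{u,i}(m)$ in context $m$. The agent sees every edge traversed.

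To obtain this form, attach to each pair $(t,s)$ a complete binary tree of decision nodes whose leaves are mapped onto the actions. To each leaf attach a complete binary tree of chance nodes that reveals a binary code of $(r_t,s_{t+1})$ one bit at a time. Its last edges carry $r_t$ and lead to $(t+1,s_{t+1})$, or to $\dagger$ if $t=H$. Unused codes have probability zero and are routed arbitrarily. A similar tree at $o$ reveals $s_1$. Then $n<N=O(HS^2AR)$. One episode of the LMDP simulates one passage through the graph, and policies transfer in both directions with the same value.

A \emph{move} at $u$ is a set $I$ equal to $\{0\}$ or $\{1\}$ at a decision node, and to $\{0,1\}$ at a chance node. In either case $\sum_{i\in I}p_{u,i}=\one$.

\subsection*{Experiments and tests}

Let $\ell(u)\le\ell(v)$. An \emph{experiment} $c$ from $u$ to $v$ consists of a deterministic policy that runs from $u$ to layer $\ell(v)$ and a score in $\{-1,0,1\}$. Both depend only on the path since $u$, and the score is zero unless the path ends at $v$. Let $\phi(c)\in U$ be the vector of expected scores in the $M$ contexts when the process starts at $u$.

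We use four operations. The experiments $-c$ and $|c|$ replace the score by its negative and by its absolute value, so $|\phi(c)|\le\phi(|c|)$. The concatenation $cc'$ runs $c$ and then $c'$ and multiplies the scores; it scores zero if $c$ misses its endpoint. An edge $e_i$ is an experiment that scores one if $e_i$ is traversed, and chooses $e_i$ at a decision node, so $\phi(e_i)=p_{u,i}$. Finally, $\sum_{i\in I}e_ic_i$ makes move $I$ and continues with $c_i$ after $e_i$. Its mean vector is $\sum_{i\in I}p_{u,i}\phi(c_i)$.

Because the process is Markov given the context, $\phi(cc')=\phi(c)\phi(c')$. If $\sigma$ leads from $o$ to $u$ and $\sigma'$ starts at $v$, then the score of $\sigma c\sigma'$ is observed in one episode and has expectation
\begin{equation}\label{factor}
\av{\phi(\sigma)\phi(c)\phi(\sigma')}.
\end{equation}
Factorizations of this kind underlie the eigenvalue arguments of \citet{hu08} and \citet{kasahara19}; the latter also vary the two outer factors separately. Those arguments invert the factors, which may be singular here.

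For each pair $(u,v)$ the algorithm keeps a list $B_{uv}$ of experiments. Initially it has one member, which always chooses edge $0$ and scores one on reaching $v$. If $\ell(u)=\ell(v)$, the list never changes, and its member has mean vector $\one$ for $u=v$ and $0$ otherwise. For $u\prec v$, the \emph{signed pieces} from $u$ to $v$ are
\[
b\quad(b\in B_{uv})\qquad\text{and}\qquad e_ib\quad(i=0,1,\ b\in B_{u_iv}).
\]
A \emph{piece} is a signed piece or its absolute value. In particular, every edge is a piece. A \emph{word} is a concatenation of pieces, possibly empty.

Put $d:=M+2$. A \emph{test} for $(u,v)$ is a pair of words $(\sigma,\sigma')$ with at most $2d$ pieces in total, where $\sigma$ leads from $o$ to $u$ and $\sigma'$ leads from $v$ to any node. A test is \emph{short} if it has at most $2d-1$ pieces.

The numerical parameters are
\begin{equation}\label{param}
\Gamma:=(100DMN)^d,\qquad \eta:=\ve\,\Gamma^{-8},\qquad \xi:=\frac{\eta}{18nD},\qquad\lambda:=1+\frac1n,
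\end{equation}
where $D$ is the least positive integer for which the resulting $\eta$ satisfies
\begin{equation}\label{D}
2^D>(1+D/\eta^2)^M.
\end{equation}
Taking logarithms gives $D=O(M^2\log(MN/\ve))$. Note that $\lambda^n<3$.

To \emph{measure} an experiment $c$ from $u$ to $v$ is to estimate (\ref{factor}) to within $\xi$ for every test, by sample means from fresh episodes. Let $\widehat\psi(c)$ be the vector of estimates. For a coefficient vector $\alpha$ indexed by $B_{uv}$, write
\[
\Phi\alpha:=\sum_{b\in B_{uv}}\alpha_b\,\phi(b),\qquad \widehat\Psi\alpha:=\sum_{b\in B_{uv}}\alpha_b\,\widehat\psi(b).
\]
A maximum over an empty set of tests is zero.

To \emph{thin} a list of coefficient vectors at scale $\gamma$, scan it once. Discard $\alpha$ if there are a previously retained $\alpha'$ and a vector $\beta$ such that
\begin{equation}\label{thin}
\|\beta\|_\infty\le\gamma,\qquad \|\widehat\Psi(\alpha-\alpha'-\beta)\|_\infty\le\eta,
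\end{equation}
and retain it otherwise. For each $\alpha'$ this is a linear program.

\subsection*{Exploration}

Exploration proceeds in rounds. Each round builds libraries $L_{uv}$ from scratch. A member $c$ of $L_{uv}$ is an experiment from $u$ to $v$, stored with a vector $\alpha(c)\in[-1,1]^{B_{uv}}$. For $b\in B_{uv}$, let $\alpha(b)$ be the corresponding unit vector, and always let $\alpha(-c):=-\alpha(c)$. If $\ell(u)=\ell(v)$, set $L_{uv}:=\pm B_{uv}$. For each $v$, and each $u\prec v$ in decreasing order of layer, do the following.

\begin{enumerate}
\item[E1.] Form the candidates $\sum_{i\in I}e_ic_i$ for all moves $I$ and all $c_i\in L_{u_iv}$. Measure the candidates and the signed pieces from $u$ to $v$.
\item[E2.] For each candidate $c$, find $\alpha(c)\in[-1,1]^{B_{uv}}$ with $\|\widehat\psi(c)-\widehat\Psi\alpha(c)\|_\infty\le2\eta$. If this is infeasible for some $c$, append that $c$ to $B_{uv}$ and start a new round.
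\item[E3.] Thin the vectors $\alpha(c)$ at scale $1/(nD)$. Let $L_{uv}$ consist of the retained candidates, the members of $B_{uv}$, and their negatives.
\end{enumerate}

Exploration stops when a round is completed. The libraries can be large, but tests are built only from the short lists $B_{uv}$. This is what keeps the exponent linear in $M$.

\setcounter{example}{0}
\begin{example}[Opposite contexts, continued]
Let $c_t$ play $a_t$ at step $t$ and score the reward. Then $\phi(c_t)=(\mu_t(a_t),-\mu_t(a_t))$, so $c_t$ alone looks like the zero experiment. A test that contains $c_{t'}$ measures $\mu_t(a_t)\mu_{t'}(a_{t'})$. If all these products are small, then at most one of the $\phi(c_t)$ is large. Lemma \ref{gram} extends this observation to arbitrary segments.
\end{example}

\subsection*{Planning}

Planning uses only the lists, libraries, and estimates of the last round. Define
\[
\widehat K_{uv}:=\operatorname{conv}\{\alpha(c):c\in L_{uv}\}.
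\]
This set is symmetric, lies in $[-1,1]^{B_{uv}}$, and contains the unit $\ell_1$ ball. Let $\iota$ denote the unit vector of the initial member of $B_{u\dagger}$. Every path ends at $\dagger$, so $\Phi\iota=\one$. Put $\gamma':=\ve/(8nD)$ and $t_j:=2j\lambda^j$. For $1\le j\le n$,
\begin{equation}\label{scale}
\lambda(t_{j-1}+1)\le t_j-1,\qquad t_j\le 6n.
\end{equation}
For each $u$ with $j=n-\ell(u)$, we build a list of pairs $(\pi,\alpha)$, where $\pi$ is a policy from $u$ and $\alpha\in t_j\widehat K_{u\dagger}$. The list at $\dagger$ contains the empty policy with $\alpha=0$. The other lists are built in decreasing order of layer.

\begin{enumerate}
\item[P1.] For each move $I$ and each choice of listed pairs $(\pi_i,\alpha_i)$ at $u_i$, $i\in I$, let $\pi$ make move $I$ and continue with $\pi_i$. Find $\widetilde\alpha\in(t_j-1)\widehat K_{u\dagger}$ such that
\[
\sum_{i\in I}\sum_{b\in B_{u_i\dagger}}(\alpha_i+g_{u,i}\iota)_b\,\widehat\psi(e_ib)-\widehat\Psi\widetilde\alpha
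\]
is at most $67n\eta$ in absolute value on every short test for $(u,\dagger)$.
\item[P2.] Round the entries of $\widetilde\alpha$ toward zero to multiples of $\gamma'$, and call the result $\alpha$. Since $\|\alpha-\widetilde\alpha\|_1\le1$, we have $\alpha\in t_j\widehat K_{u\dagger}$.
\item[P3.] Thin the vectors $\alpha$ at scale $\gamma'$, and list the retained pairs $(\pi,\alpha)$.
\end{enumerate}

The \emph{predicted value} of a pair listed at $o$ is the entry of $\widehat\Psi\alpha$ for the test with two empty words. The algorithm returns a listed policy of largest predicted value.

\section{Lower Bounds on the Running Time}\label{sec:lower}

\citet[][Theorem 3.1]{kwon21a} show that finding an $\ve$-optimal policy requires $\Omega((SA/M)^M\ve^{-2})$ episodes in the worst case. The exponent of the problem size in Proposition \ref{main} must therefore grow linearly in $M$. This leaves the possibility of a running time that, like the number of episodes, has a fixed power of $1/\ve$. We exclude it under a standard hypothesis.

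\begin{assumption}\label{eth}
There is $c_0>0$ such that no randomized algorithm decides the satisfiability of 3-CNF formulas with $k$ clauses in time $O(2^{c_0k})$ with error probability at most $1/3$.
\end{assumption}

Assumption \ref{eth} is the randomized exponential time hypothesis, stated in terms of clauses through the sparsification lemma of \citet{impagliazzo01}.

\begin{proposition}\label{lower}
Suppose that Assumption \ref{eth} holds, and fix $M\ge2$. No algorithm, given $\ve$ and the parameters of an LMDP with at most $M$ contexts and $S=A=R=2$, returns an $\ve$-optimal policy with probability at least $3/4$ in time $q(L)\,\ve^{-c_0M/13}$. Here $L$ is the input length, $q$ is any polynomial, and the time includes running the policy for one episode.
\end{proposition}

Proposition \ref{lower} applies to learning as well, because episodes can be simulated from the parameters. \citet{chen24} prove a planning lower bound for separated LMDPs under the exponential time hypothesis. Proposition \ref{lower} concerns instead the dependence on $\ve$ for each fixed $M$.

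\section{Conclusion}

Latent MDPs with a fixed number of contexts can be learned in polynomial time without identifying their parameters and without any separation between contexts. The degree of the polynomial is $O(M)$, which is optimal up to a constant factor: unconditionally for the problem size, and under Assumption \ref{eth} for $1/\ve$. We do not determine the best constants in these exponents.

\section{Proofs}\label{sec:proofs}

We prove Proposition \ref{main} through five lemmas. In all of them we assume that every estimate made so far has error at most $\xi$. The probability of this event is bounded at the end.

For $u\prec v$ and $y\in\mathbb{R}^M$, let $\|y\|^+_{uv}$ be the maximum of $|\av{\phi(\sigma)y\phi(\sigma')}|$ over all tests for $(u,v)$, and let $\|y\|_{uv}$ be the maximum over short tests. Both are seminorms. For experiments $c$ from $u$ to $v$ and coefficients with $\sum_c|\kappa_c|\le18nD$,
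\begin{equation}\label{acc}
\Big|\ \big\|\textstyle\sum_c\kappa_c\widehat\psi(c)\big\|_\infty-\big\|\sum_c\kappa_c\phi(c)\big\|^+_{uv}\ \Big|\le\eta.
\end{equation}
The same holds when both terms are restricted to short tests.

\begin{lemma}\label{size}
(a) No list $B_{uv}$ ever has more than $D$ members, and every vector found in E2 satisfies $\|\phi(c)-\Phi\alpha(c)\|^+_{uv}\le3\eta$.

(b) Thinning vectors in $[-6n,6n]^{B_{uv}}$ at scale $\gamma\le1$ retains at most $(1+12n/\gamma)^M$ of them. For each input $\alpha$ there are a retained $\alpha'$ and a vector $\beta$ with $\|\beta\|_\infty\le\gamma$ and $\|\Phi(\alpha-\alpha'-\beta)\|^+_{uv}\le2\eta$.
\end{lemma}

\begin{proof}
(a) While $|B_{uv}|\le D$, the bound $3\eta$ follows from (\ref{acc}). If E2 is infeasible for $c$, then (\ref{acc}) gives $\|\phi(c)-\Phi\alpha\|^+_{uv}>\eta$ for every $\alpha\in[-1,1]^{B_{uv}}$. By the minimax theorem, some $\tau$ in the convex hull of the vectors $\pm w\phi(\sigma)\phi(\sigma')$ satisfies
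\[
\tau^\top\phi(c)>\eta+\sum_{b\in B_{uv}}|\tau^\top\phi(b)|.
\]
Moreover, $\|\tau\|_2\le\|\tau\|_1\le1$. Let $\Lambda:=\eta^2I_M+\sum_b\phi(b)\phi(b)^\top$, where the sum is over the members appended so far. Then $(\tau^\top\phi(c))^2>\tau^\top\Lambda\tau$, so $\phi(c)^\top\Lambda^{-1}\phi(c)>1$ by the Cauchy--Schwarz inequality. Appending $c$ therefore at least doubles $\det\Lambda$. After $D$ additions we would have
\[
2^D\eta^{2M}\le\det\Lambda\le(\operatorname{tr}\Lambda/M)^M\le(\eta^2+D)^M,
\]
contrary to (\ref{D}). Hence there are at most $D-1$ additions.

(b) The second claim follows from (\ref{thin}) and (\ref{acc}), since $\|\alpha-\alpha'-\beta\|_1\le13nD$. For the first, let $X:=\Phi[-1,1]^{B_{uv}}$. If $\Phi(\alpha-\alpha')\in\gamma X$, then (\ref{thin}) is feasible by (\ref{acc}). The sets $\Phi\alpha+(\gamma/2)X$ for retained $\alpha$ are therefore disjoint. They lie in $(6n+\gamma/2)X$. Comparing volumes in the span of $X$, whose dimension is at most $M$, gives the bound. If $X=\{0\}$, at most one vector is retained.
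\end{proof}

By Lemma \ref{size}(a), exploration ends within $N^2D$ rounds. From now on, all objects refer to the last round. For sets $X_0,X_1\subset\mathbb{R}^M$, define
\[
T_u(X_0,X_1):=\bigcup_{I}\ \sum_{i\in I}p_{u,i}X_i,
\]
where the union is over moves at $u$. This operation is monotone and satisfies
\begin{equation}\label{T}
\begin{gathered}
T_u(X_0+X_0',X_1+X_1')\subset T_u(X_0,X_1)+T_u(X_0',X_1'),\\
T_u(X_0y,X_1y)=T_u(X_0,X_1)y,\qquad T_u(U,U)\subset U.
\end{gathered}
\end{equation}
Set $C_{vv}:=[-1,1]\one$, set $C_{uv}:=\{0\}$ for $u\ne v$ in the same layer, and set $C_{uv}:=T_u(C_{u_0v},C_{u_1v})$ for $u\prec v$. These are the mean vectors of all experiments when scores may range over $[-1,1]$. We have $C_{uv}\subset U$, and $tC_{uv}\subset C_{uv}$ for $|t|\le1$. Their counterparts in the algorithm are $K_{uv}:=\Phi\widehat K_{uv}$. If $\ell(u)=\ell(v)$, then $K_{uv}=C_{uv}$.

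For $u\prec v$, let $c$ range over the at most $3D$ signed pieces from $u$ to $v$, counted with multiplicity, and define
\[
Z_{uv}:=\Big\{z=\sum_c\kappa_c\phi(c):\ \max_c|\kappa_c|\le1,\ \|z\|_{uv}\le\eta\Big\},\qquad \rho_{uv}:=\sum_c\phi(|c|).
\]
The set $Z_{uv}$ contains the errors that short tests cannot detect. It is compact, convex, and symmetric, and
\begin{equation}\label{dom}
|y|\le\rho_{uv}\le3D\one\qquad\text{for all }y\in Z_{uv}\cup K_{uv}.
\end{equation}

\begin{lemma}\label{inv}
For $u\prec v$, we have $T_u(K_{u_0v},K_{u_1v})\subset\lambda K_{uv}+11Z_{uv}$.
\end{lemma}

\begin{proof}
The right side is convex. It is therefore enough to consider $y=\sum_{i\in I}p_{u,i}\Phi\alpha(c_i)$ with $c_i\in L_{u_iv}$. Let $c=\sum_{i\in I}e_ic_i$ be the corresponding candidate. If $\ell(u)+1=\ell(v)$, then $y=\phi(c)$. Otherwise, each short test $(\sigma,\sigma')$ for $(u,v)$ gives a test $(\sigma e_i,\sigma')$ for $(u_i,v)$, so
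\[
\|y-\phi(c)\|_{uv}\le\sum_{i\in I}\|\Phi\alpha(c_i)-\phi(c_i)\|^+_{u_iv}\le6\eta.
\]
Lemma \ref{size} gives $\|\phi(c)-\Phi\alpha(c)\|_{uv}\le3\eta$. It also gives $c'\in L_{uv}$ and $\beta$ with $\|\beta\|_1\le1/n$ such that $\|\Phi(\alpha(c)-\alpha(c')-\beta)\|_{uv}\le2\eta$. Thus $z:=y-\Phi(\alpha(c')+\beta)$ has $\|z\|_{uv}\le11\eta$. It is a combination of signed pieces with coefficients at most $2$ in absolute value, so $z\in11Z_{uv}$. Finally, $\alpha(c')+\beta\in\lambda\widehat K_{uv}$ because $\widehat K_{uv}$ is convex and contains the unit $\ell_1$ ball.
\end{proof}

Define $W_o:=\one$ and, for $v\ne o$,
\[
W_v:=\sum_{j=1}^d\ \sum_{o=x_0\prec\cdots\prec x_j=v}\ \prod_{i=1}^j\rho_{x_{i-1}x_i}.
\]
Then $W_v$ is a sum of at most $(3DN)^d$ nonnegative vectors $\phi(\sigma)$, where each $\sigma$ is a word from $o$ to $v$ with at most $d$ pieces. The next lemma is the main step. Its conclusion involves absolute values, so it leaves no room for cancellation between contexts.

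\begin{lemma}\label{gram}
If $x_0\prec\cdots\prec x_d$ and $z_i\in Z_{x_{i-1}x_i}$ for $1\le i\le d$, then
\[
\av{W_{x_0}|z_1|\cdots|z_d|}\le\Gamma^2\eta.
\]
\end{lemma}

\begin{proof}
Write $\rho_i:=\rho_{x_{i-1}x_i}$. By (\ref{dom}), $z_i=\rho_ih_i$ for some $h_i\in U$. Put $\omega:=wW_{x_0}\rho_1\cdots\rho_d\ge0$ and $G_{ij}:=\sum_m\omega(m)h_i(m)h_j(m)$. For $i\ne j$,
\[
G_{ij}=\Big\langle W_{x_0}\,z_iz_j\prod_{k\ne i,j}\rho_k\Big\rangle.
\]
Expand $W_{x_0}$ into words, and expand $z_j$ and the $\rho_k$ into pieces. Each resulting term is a short test applied to $z_i$, with a coefficient in $[-1,1]$. Hence
\[
|G_{ij}|\le\theta:=(3DN)^d(3D)^{d-1}\eta\qquad(i\ne j).
\]
The matrix $G$ has rank at most $M$. Every principal submatrix of order $M+1$ is therefore singular and cannot be strictly diagonally dominant. So among any $M+1$ indices there is one with $G_{ii}\le M\theta$. Since $d=M+2$, two distinct indices $i,j$ have this property. By the Cauchy--Schwarz inequality,
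\[
\av{W_{x_0}|z_1|\cdots|z_d|}\le\sum_m\omega(m)|h_i(m)h_j(m)|\le\sqrt{G_{ii}G_{jj}}\le M\theta\le\Gamma^2\eta.\qedhere
\]
\end{proof}

We next show that words with at most $d$ pieces cover every node in every context.

\begin{lemma}\label{cover}
For every node $v^*$ and every $y\in C_{ov^*}$, we have $w|y|\le33^dwW_{v^*}+\Gamma^4\eta\one$.
\end{lemma}

\begin{proof}
Fix $m$. The maximum of $|y(m)|$ over $C_{ov^*}$ is the largest probability of reaching $v^*$ in context $m$. By backward induction, it is attained by fixing one move at each node. Let $P(u,u')$ be the transition probabilities of the resulting Markov chain. Put
\[
k_{uv}:=\max_{y\in K_{uv}}y(m)\ge0,\qquad\zeta_{uv}:=\max_{z\in Z_{uv}}|z(m)|.
\]
Lemma \ref{inv} gives
\begin{equation}\label{super}
\sum_{u'}P(u,u')k_{u'v}\le\lambda k_{uv}+11\zeta_{uv}\qquad(u\prec v).
\end{equation}

We truncate the chain wherever its mass exceeds $33^dW_u(m)$. Define the mass $F$ entering a node and the mass $f$ leaving it by $F(o):=1$ and
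\[
f(u):=\min\{F(u),33^dW_u(m)\},\qquad F(u'):=\sum_uf(u)P(u,u')\quad(u'\ne o).
\]
Fix any $v$, and let $\Sigma_l:=\sum_{\ell(u)=l}F(u)k_{uv}$. Then $\Sigma_0=k_{ov}$ and $\Sigma_{\ell(v)}=F(v)$. By (\ref{super}) and $f\le F$, we have $\Sigma_{l+1}\le\lambda\Sigma_l+11\sum_{\ell(u)=l}f(u)\zeta_{uv}$ for $l<\ell(v)$. Since $\lambda^n<3$,
\[
F(v)\le3k_{ov}+33\sum_{x\prec v}f(x)\zeta_{xv}.
\]
Substituting this inequality into itself $d-1$ times, again with $f\le F$, gives
\begin{equation}\label{iter}
F(v)\le\sum_{j=0}^{d-1}3\cdot33^j\!\!\sum_{x_0\prec\cdots\prec x_j=v}\!\! k_{ox_0}\prod_{i=1}^j\zeta_{x_{i-1}x_i}
+33^d\!\!\sum_{x_0\prec\cdots\prec x_d=v}\!\! f(x_0)\prod_{i=1}^d\zeta_{x_{i-1}x_i}.
\end{equation}

In the first term, use $k_{oo}=1$ and bound every other factor by the corresponding $\rho(m)$, as (\ref{dom}) allows. Each product in $W_v(m)$ then occurs at most twice, once with $x_0=o$ and once with $x_0\ne o$. The first term is thus at most $6\cdot33^{d-1}W_v(m)\le33^dW_v(m)$. It follows that $F(v)-f(v)$ is at most the second term of (\ref{iter}).

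That term contains at most $N^d$ chains. For each one, use $f(x_0)\le33^dW_{x_0}(m)$ and apply Lemma \ref{gram} to vectors $z_i$ that attain $\zeta_{x_{i-1}x_i}$. Summing over $v$, we obtain
\[
w_m\sum_v\big(F(v)-f(v)\big)\le33^{2d}N^{d+1}\Gamma^2\eta\le\Gamma^4\eta.
\]
The untruncated chain reaches $v^*$ with probability at most $f(v^*)$ plus the total mass removed, which is $\sum_v(F(v)-f(v))$. Since $f(v^*)\le33^dW_{v^*}(m)$, the lemma follows.
\end{proof}

Each $Z_{xv}$ contains vectors $z^1_{xv},\ldots,z^M_{xv}$ such that $Z_{xv}\subset\sum_k[-1,1]z^k_{xv}$. Indeed, choose in $Z_{xv}$ a basis of its span with largest absolute determinant, apply Cramer's rule, and pad the basis with zeros. These vectors are used only in the analysis. For $\ell(u)\le\ell(v)$, define
\[
E_{uv}:=\sum_{x:\ \ell(u)\le\ell(x)<\ell(v)}\ \sum_{k=1}^MC_{ux}\,z^k_{xv},
\]
where an empty sum is $\{0\}$. The terms with $x=u$ contain $Z_{uv}$. By (\ref{T}), the terms with $u\prec x$ contain $T_u(E_{u_0v},E_{u_1v})$. Hence
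\begin{equation}\label{E}
T_u(E_{u_0v},E_{u_1v})+Z_{uv}\subset E_{uv}\qquad(u\prec v).
\end{equation}

The last lemma shows that an error which short tests cannot detect remains small after any experiment from the root.

\begin{lemma}\label{complete}
If $v\prec\dagger$, $y\in C_{ov}$, and $z\in Z_{v\dagger}$, then $|\av{yz}|\le\Gamma^7\eta$.
\end{lemma}

\begin{proof}
We first show, for all pairs, that $C_{uv}\subset\lambda^j(K_{uv}+11E_{uv})$ with $j=\ell(v)-\ell(u)$. This holds for $j=0$. If it holds for $j-1$, then (\ref{T}), Lemma \ref{inv}, and (\ref{E}) give
\[
C_{uv}\subset\lambda^{j-1}\big(\lambda K_{uv}+11Z_{uv}+11T_u(E_{u_0v},E_{u_1v})\big)\subset\lambda^j(K_{uv}+11E_{uv}).
\]
In particular, for every $v$,
\[
C_{ov}\subset3K_{ov}+33\sum_{x\prec v}\sum_{k=1}^MC_{ox}z^k_{xv}.
\]
Applying this inclusion $d$ times writes $y$ as a sum of terms of two kinds:
\[
3\cdot33^jy_0z_1\cdots z_j\quad(j<d,\ y_0\in K_{ox_0}),\qquad 33^dy_0z_1\cdots z_d\quad(j=d,\ y_0\in C_{ox_0}).
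\]
Here $x_0\prec\cdots\prec x_j=v$ and $z_i\in Z_{x_{i-1}x_i}$, and there are at most $(MN)^j$ terms for each $j$.

For $j<d$, the vector $y_0z_1\cdots z_j$ expands into at most $(3D)^{j+1}$ words from $o$ to $v$, with coefficients in $[-1,1]$. Each word has at most $d$ pieces and so gives a short test for $(v,\dagger)$. These terms contribute at most
\[
\sum_{j<d}3(33MN)^j(3D)^{j+1}\eta\le\Gamma\eta
\]
to $|\av{yz}|$. For $j=d$, inequality (\ref{dom}) and Lemmas \ref{cover} and \ref{gram} give
\[
|\av{y_0z_1\cdots z_dz}|\le3D\big(33^d\Gamma^2\eta+M(3D)^d\Gamma^4\eta\big).
\]
Multiplying by $(33MN)^d$, we see that these terms contribute at most $(\Gamma^4+\Gamma^6)\eta$. The total is at most $\Gamma^7\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
We first show that P1 is feasible. For a choice made there, put
\[
y:=\sum_{i\in I}p_{u,i}\Phi(\alpha_i+g_{u,i}\iota),\qquad t:=t_{j-1}+1\le6n.
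\]
Since $\alpha_i+g_{u,i}\iota\in t\widehat K_{u_i\dagger}$, Lemma \ref{inv} gives $y\in\lambda tK_{u\dagger}+11tZ_{u\dagger}$. By (\ref{scale}), some $\widetilde\alpha\in(t_j-1)\widehat K_{u\dagger}$ satisfies $\|y-\Phi\widetilde\alpha\|_{u\dagger}\le66n\eta$. The expression in P1 has at most $3D$ coefficients, each at most $6n$ in absolute value. Hence (\ref{acc}) shows that this $\widetilde\alpha$ is feasible.

Conversely, (\ref{acc}) shows that every feasible $\widetilde\alpha$ satisfies $y-\Phi\widetilde\alpha\in68nZ_{u\dagger}$. Rounding gives $\Phi(\widetilde\alpha-\alpha)\in D\gamma'U$. Lemma \ref{size}(b) gives a retained $\alpha'$ with $\Phi(\alpha-\alpha')\in13nZ_{u\dagger}+D\gamma'U$, where we take $\alpha'=\alpha$ if $\alpha$ is itself retained. Therefore,
\begin{equation}\label{step}
y-\Phi\alpha'\in81nZ_{u\dagger}+2D\gamma'U.
\end{equation}

For a deterministic policy $\pi$ from $u$, let $V^\pi\in\mathbb{R}^M$ be its vector of expected total rewards in the $M$ contexts. If $\pi$ makes move $I$ and continues with $\pi_i$, then $V^\pi=\sum_{i\in I}p_{u,i}(g_{u,i}\one+V^{\pi_i})$. For $j=n-\ell(u)$, put $Y_u:=81nE_{u\dagger}+2jD\gamma'U$. We claim that
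\begin{enumerate}
\item[(i)] every pair $(\pi,\alpha)$ listed at $u$ satisfies $V^\pi-\Phi\alpha\in Y_u$;
\item[(ii)] for every deterministic policy $\pi$ from $u$, some pair $(\pi',\alpha')$ listed at $u$ satisfies $V^\pi-\Phi\alpha'\in Y_u$.
\end{enumerate}
Both claims hold at $\dagger$. Suppose they hold at $u_0$ and $u_1$. For (i), take the vectors $\alpha_i$ from which the pair was built. For (ii), take the vectors $\alpha_i$ that (ii) provides for the continuations $\pi_i$. In either case,
\[
V^\pi-y=\sum_{i\in I}p_{u,i}(V^{\pi_i}-\Phi\alpha_i)\in T_u(Y_{u_0},Y_{u_1}).
\]
Adding (\ref{step}) and using (\ref{T}) and (\ref{E}) proves both claims at $u$.

By Lemma \ref{complete}, every $y\in Y_o$ satisfies $|\av{y}|\le81nNM\Gamma^7\eta+2nD\gamma'$. The predicted value of a pair differs from $\av{\Phi\alpha}$ by at most $6nD\xi\le\eta$. By (\ref{param}) and $d\geq3$, the sum of these two bounds is at most
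\[
82N^2M\ve/\Gamma+\ve/4\le\ve/2.
\]
Some deterministic policy is optimal, since a randomized policy is a mixture of deterministic ones. By (ii), the largest predicted value is at least the optimal value minus $\ve/2$. By (i), the value of the returned policy is at least its predicted value minus $\ve/2$. The returned policy is thus $\ve$-optimal. The rewards $g_{u,i}$ enter only in planning, which justifies Remark 1.

It remains to count episodes and operations. While all estimates are accurate, Lemma \ref{size} gives at most $N^2D$ rounds and $|L_{uv}|\le2D+2(1+12n^2D)^M$. At most $6DN$ pieces start at any node, so each pair has at most $(2d+1)^2(6DN)^{2d}$ tests. The number of estimates is therefore at most a deterministic bound $J=(DMN)^{O(M)}$.

Use $\lceil2\xi^{-2}\log(2J/\delta)\rceil$ fresh episodes for each estimate. Conditional on the past, its error exceeds $\xi$ with probability at most $\delta/J$ by Hoeffding's inequality. With probability at least $1-\delta$, none of the first $J$ estimates has such an error, and exploration then ends within them. Since $\xi^{-1}=(DMN)^{O(M)}/\ve$, $D=O(M^2\log(MN/\ve))$, and $N=O(HS^2AR)$, this gives the stated number of episodes.

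Each experiment or policy is stored as a move, a sign, and at most two pointers to earlier objects, so it can be run in $O(n)$ steps. Each planning list has at most $(1+96n^2D/\ve)^M$ members by Lemma \ref{size}(b). The algorithm therefore solves $(DMN/\ve)^{O(M)}$ linear programs, each with $(DMN)^{O(M)}$ variables and constraints. Bit lengths do not grow across layers, because the programs in E2 involve only sample means and $\eta$, and P2 rounds to a fixed grid. Polynomial-time linear programming gives the stated running time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Take a 3-CNF formula with $k$ clauses. For clause $j$, introduce two new binary variables, and let $\Delta_j$ be the sum of these variables and the three literals, minus $3$. Let $x\in\{0,1\}^h$, $h\le5k$, collect all variables. The formula is satisfiable if and only if some $x$ makes every $\Delta_j$ vanish. Each $\Delta_j$ is an integer affine function with $|\Delta_j(x)|\le3$, and its coefficients, including the constant, have absolute sum at most $8$.

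Put $J:=\lfloor M/2\rfloor$ and $Q:=3\cdot4^{\lceil k/J\rceil}$. Divide the clauses into $J$ groups of at most $\lceil k/J\rceil$ each. Within group $i$, add the $\Delta_j$ with weights $1,4,4^2,\ldots$ to obtain
\[
F_i(x)=\sum_{t=0}^hb_{it}x_t,\qquad x_0:=1,\qquad \sum_t|b_{it}|\le Q.
\]
A nonzero $\Delta_j(x)$ is not divisible by $4$. Hence $F_i(x)=0$ if and only if every $\Delta_j(x)$ in group $i$ is zero.

Construct an LMDP with $2J$ equally likely contexts $(i,\pm)$ and two states, alive and dead. The agent starts alive, and death is absorbing. At step $t=0,\ldots,h$, an agent who is alive and takes action $x_t$ survives with probability
\[
\exp\big((\pm b_{it}x_t-|b_{it}|)/Q\big),
\]
where the action at step $0$ is ignored and $x_0=1$. These steps pay nothing. One final step pays $1$ if the agent is dead, so $H=h+2$. The action sequence $x$ has value
\[
1-\frac1J\sum_{i=1}^J\kappa_i\cosh\big(F_i(x)/Q\big),\qquad\kappa_i:=\exp\Big(-\sum_t|b_{it}|/Q\Big)\ge1/e.
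\]
Any policy, when shown the history in which it stays alive, produces a random sequence $x$. Its value is the expectation of the last display.

Let $\ve:=1/(180JQ^2)$, and suppose the formula is satisfiable. The optimal sequences are those with $F_i(x)=0$ for all $i$. Every other sequence loses at least $1/(2eJQ^2)\ge30\ve$. Round the survival probabilities to rationals in $[0,1]$ within $\ve/H$. This changes every value by at most $\ve$, and the rounded instance can be computed in time polynomial in $k$. An $\ve$-optimal policy for the rounded instance is $3\ve$-optimal for the original one. It therefore produces a common zero of the $F_i$ with probability at least $9/10$.

Run the supposed algorithm on the rounded instance, run its policy once on the history in which it stays alive, and accept if the resulting $x$ is a common zero. This procedure never accepts an unsatisfiable formula. It accepts a satisfiable one with probability at least $(3/4)(9/10)>2/3$. Since $M$ is fixed and $M/J\le3$, its running time is a polynomial in $k$ times
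\[
\ve^{-c_0M/13}=O\big(2^{4c_0Mk/(13J)}\big)=O\big(2^{12c_0k/13}\big).
\]
This contradicts Assumption \ref{eth}.
\end{proof}

\end{document}
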